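\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\cN{{\mathcal N}}
\newcommand\cD{{\mathcal D}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cC{{\mathcal C}}
\newcommand\cM{{\mathcal M}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\eps{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title[Divergence of the thermal conductivity]{Divergence of the thermal conductivity for a momentum conservative anharmonic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the unpinned chain of anharmonic oscillators with the energy and momentum conserving noise of Basile, Bernardin and Olla. For an even interaction potential, not necessarily convex, we prove that the Green-Kubo conductivity truncated at time $t$ grows like $t^{1/2+o(1)}$. The conductivity of the system of size $N$ is therefore $N^{1/2+o(1)}$, where only the upper bound was known. For potentials without symmetry we prove that the conductivity is infinite, with a power law lower bound. No smallness is required of the anharmonicity or of the temperature, and the results hold in both the canonical and the microcanonical ensemble.
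\end{abstract}

\maketitle

\section{Introduction}

Fourier's law is believed to fail in one-dimensional chains of oscillators that conserve momentum \cite{llp}. The failure should be visible in the Green-Kubo formula. If $J$ is the total energy current of a chain of $N$ atoms in equilibrium at temperature $T$, then
\begin{equation}\label{gk}
\kappa_N(t)=\frac1{2T^2tN}\,\E\Big[\Big(\int_0^tJ(s)\,ds\Big)^2\Big]
\end{equation}
should grow like a power of $t$. Nonlinear fluctuating hydrodynamics \cite{vb,spohn} predicts the exponent $1/3$ for a generic interaction, and $1/2$ for an even interaction at zero tension.

Basile, Bernardin and Olla \cite{bbo} added to the Hamiltonian dynamics a local noise on the momenta which conserves energy and momentum. For the harmonic chain they proved that \eqref{gk}, at times proportional to $N$, is of order $\sqrt N$. For an even anharmonic potential with $0<c_-\le V''\le c_+$ they obtained the upper bound $C\sqrt N$ in the canonical ensemble. Whether the conductivity of the anharmonic chain diverges at all was left open.

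Later results concern harmonic, nearly harmonic, or special interactions. In the harmonic chain the energy follows a fractional heat equation \cite{jko}. This behavior persists for an anharmonicity that vanishes in the scaling limit; see \cite{bgjs} for a lattice field model and \cite{ho} for the chain with exchanges of momenta. At fixed anharmonicity the closest result is due to Bernardin and Gon\c calves \cite{bg}. They consider a related model with two conservation laws, an exponential interaction, and a noise acting on all the variables, and they bound the Laplace transform of the current correlation from below by $c\lambda^{-1/4}$. Doyon \cite{doyon} derives lower bounds on superdiffusion from assumptions on the clustering of space-time correlations. To our knowledge, divergence has not been proved for the model of \cite{bbo} with any fixed anharmonic potential.

Here we prove it for a general class of potentials, and we determine the exponent when the potential is even, as it is in \cite{bbo}. We do not identify possible logarithmic corrections, and for asymmetric potentials our bound does not reach the predicted exponent $1/3$. Only dimension one is considered.

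Two difficulties have to be overcome. The first is that the noise does not act on the positions. That the Hamiltonian flow transmits its effect to them is the idea behind the ergodic theorem of \cite{ffl}, and it is used quantitatively in \cite{ho} for weak anharmonicity. We obtain in this way, at fixed anharmonicity, a second order Boltzmann-Gibbs principle in the spirit of \cite{gj}, for correlations of any number of points. It reduces the resolvent equation to a hierarchy for the two sound modes and the heat mode. The first equation of the hierarchy gives the exponent $1/4$, as in the resolvent method of \cite{lqsy,bg}.

The second difficulty is that sound waves are scattered by fluctuations of the temperature, even if the potential is symmetric. To bound this scattering we need to know that the heat mode relaxes fast. Its relaxation is caused by long-lived sound waves, so each estimate requires the other. We show that going once around this loop, at all levels of the hierarchy together, improves a loss $M$ into $M^{7/8}$. Iteration then gives the exponent $1/2$. A recursion over all the levels of a resolvent hierarchy was used by Yau \cite{yau} for the two-dimensional exclusion process.

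Section \ref{sec:dyn} describes the model and section \ref{sec:res} states the results. Section \ref{sec:apriori} collects a priori estimates. The Boltzmann-Gibbs principle is proved in section \ref{sec:bg}, and the hierarchy is derived in section \ref{sec:hier}. Section \ref{sec:even} contains the iteration, and section \ref{sec:end} completes the proofs. The appendix compares the ensembles.

\medskip
\textbf{Notations}: $\Z_N$ is the discrete circle of length $N$ and $\tau_x$ is the shift by $x$. We set $\nabla f(x)=f(x)-f(x-1)$, and $\nabla_i$ is this gradient in the variable $x_i$. Constants do not depend on $N$, on $t$, on the Laplace parameter $\lambda$, or on the positions of sites. \emph{Bounded} means bounded by such a constant, and \emph{near} means at bounded distance.

\section{The dynamics}\label{sec:dyn}

Atom $x\in\Z_N$ has momentum $p_x$, and $r_x=q_{x+1}-q_x$ is the stretch of the spring on its right. The energy is the sum of the $e_x=p_x^2/2+V(r_x)$. We assume throughout that $V$ is smooth, that each of its derivatives grows at most polynomially, and that
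\begin{equation}\label{V}
\liminf_{|r|\to\infty}\ \mathrm{sgn}(r)\,V'(r)>0 .
\end{equation}
This covers all nonconstant polynomials bounded from below, in particular the Fermi-Pasta-Ulam potentials. It also covers the potentials of \cite{bbo} whose higher derivatives grow at most polynomially.

The generator is $L=A+\gamma S$, with $\gamma>0$ and
\begin{gather*}
A=\sum_x\big\{(p_{x+1}-p_x)\partial_{r_x}+F_x\partial_{p_x}\big\},\qquad F_x=V'(r_x)-V'(r_{x-1}),\qquad S=\frac16\sum_zY_z^2,\\
Y_z=(p_z-p_{z+1})\partial_{p_{z-1}}+(p_{z+1}-p_{z-1})\partial_{p_z}+(p_{z-1}-p_z)\partial_{p_{z+1}} .
\end{gather*}
The sums of the $r_x$, of the $p_x$ and of the $e_x$ are conserved.

Fix $T>0$ and let $\mu$ be the product probability measure proportional to $\exp(-\sum_xe_x/T)$. It has zero tension, $\mu(V')=0$. A tension $P$ can be included by changing $V(r)$ into $V(r)-Pr$, as long as \eqref{V} holds. We denote by $\av\cdot$ any one of the following stationary measures:
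\begin{itemize}
\item the measure $\mu$;
\item the canonical measure, which is $\mu$ conditioned on $\sum r_x=N\mu(r_0)$;
\item the microcanonical measure, conditioned also on $\sum p_x=0$ and $\sum e_x=N\mu(e_0)$.
\end{itemize}
For even $V$ the last two are the ensembles of \cite{bbo}. In each case $A$ and the $Y_z$ are antisymmetric, and the measure is invariant under permutations of the stretches and under permutations of the momenta. The word \emph{centered} always refers to $\mu$.

We now introduce the normal modes, as in \cite{spohn}. Let $\sigma^2$ be the variance of $e_0$ under $\mu$, and define at each site
\[
\xi^0=\frac{e-\mu(e)}\sigma,\qquad \rho=r-\mu(r)-\mu(r\xi^0)\xi^0,\qquad v=\sqrt{\frac T{\mu(\rho^2)}},\qquad \xi^{\pm}=\frac{p\mp v\rho}{\sqrt{2T}} .
\]
The heat mode $\xi^0$ and the sound modes $\xi^\pm$ are centered and orthonormal under $\mu$. Mode indices take the values $+1,0,-1$. The Hamiltonian currents of $r_x,p_x,e_x$ are $-p_{x+1}$, $-V'(r_x)$ and $-V'(r_x)p_{x+1}$. Taking linear combinations, we write $A\xi^a_x=-\nabla w^a_x$.

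The product Gibbs measures close to $\mu$ have one-site density proportional to $\exp(\beta_rr+\beta_pp+\beta_ee)$. We parametrize them by the means $m=(m^+,m^0,m^-)$ of the modes, and we call $\tilde f(m)$ the Gibbs average of a local function $f$. Integration by parts gives $\mu(V'\xi^0)=0$ and $\mu(V'\rho)=T$. Hence the Gibbs average of $V'$ is $v^2\tilde\rho+O(|m|^2)$, and
\begin{equation}\label{H}
\tilde w^a=va\,m^a+\frac12\sum_{b,c}H^a_{bc}m^bm^c+O(|m|^3),
\end{equation}
with $H^a$ symmetric. The only nonzero entries of $H^0$ are $H^0_{\pm\pm}=\pm vT/\sigma$. If $V$ is even, the tension is an odd function of the mean stretch, and therefore
\begin{equation}\label{parity}
H^\pm_{bc}=0\quad\text{unless exactly one of $b,c$ is $0$.}
\end{equation}

We also need a standard symmetry of the currents. Put
\[
C_{abc}=\mu(\xi^a_0\xi^b_0\xi^c_0),\qquad K_{abc}=\mu\big(w^a_0(\xi^b_0+\xi^b_1)(\xi^c_0+\xi^c_1)\big).
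\]
Differentiating \eqref{H} twice in the parameters conjugate to the modes gives $K_{abc}=H^a_{bc}+va\,C_{abc}$. The averages of the currents of $r,p,e$ form the gradient of $\beta_r\beta_p/\beta_e$, so $K$ is symmetric in its three indices. It follows that
\begin{equation}\label{sym}
K_{abc}-vc\,C_{abc}=H^c_{ab}.
\end{equation}

\section{The Green-Kubo formula and the main results}\label{sec:res}

The total instantaneous energy current is
\[
J=-\frac12\sum_xV'(r_x)(p_x+p_{x+1}),
\]
since the contribution of the noise is a gradient. We define $\kappa_N(t)$ by \eqref{gk}, for the process started from $\av\cdot$. The integrated current used in \cite{bbo} contains in addition a martingale of variance $O(Nt)$. This changes $\sqrt{\kappa_N(t)}$ by a bounded amount and does not affect the statements below. We also set
\[
\hat\kappa_N(\lambda)=\frac1N\int_0^\infty e^{-\lambda t}\,\E[J(t)J(0)]\,dt=\frac1N\av{J\,(\lambda-L)^{-1}J}.
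\]
Both theorems hold for every $T>0$, every $\gamma>0$ and each of the three ensembles.

\begin{theo}\label{th:even}
Let $V$ be even. There is a constant $C$ with the following property. For all $\eps>0$ and $b>0$ there exists $t_0$ such that
\[
t^{1/2-\eps}\le\kappa_N(t)\le C\,t^{1/2}\qquad\text{whenever }t_0\le t\le bN .
\]
\end{theo}

The conductivity of the finite system is defined in \cite{bbo} by taking $t$ proportional to $N$. It is thus equal to $N^{1/2+o(1)}$.

\begin{theo}\label{th:gen}
Assume no symmetry of $V$. There is a constant $C$ with the following property. For all $\eps>0$ and $b>0$ there exists $t_0$ such that, whenever $t_0\le t\le bN$,
\[
\hat\kappa_N(1/t)\ge t^{1/4-\eps}\qquad\text{and}\qquad t^{1/10-\eps}\le\kappa_N(t)\le C\,t^{1/2}.
\]
In particular $\lim_{t\to\infty}\liminf_{N\to\infty}\kappa_N(t)=+\infty$.
\end{theo}

From now on we assume
\[
N^{-5/4}\le\lambda\le1 .
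\]
We write $X\prec X'$ if for every $\eps>0$ there is $C_\eps$ such that $X\le C_\eps\lambda^{-\eps}X'$ for all $N\ge C_\eps$ and all $\lambda$ in this range. Constants may depend on the number of points of a correlation function and on the local functions in it. For a given $\eps$, only finitely many of these will be used.

\section{A priori estimates on the resolvent}\label{sec:apriori}

Define
\[
u=\cN^{-1}(\lambda-L)^{-1}J,\qquad \cN^2=1+\hat\kappa_N(\lambda).
\]
The function $u$ is translation invariant. The coefficients of $L$ are smooth and the energy has compact sublevel sets. Hence smooth compactly supported functions are preserved by the semigroup and form a core. This justifies the energy estimate
\begin{equation}\label{energy}
\lambda\av{u^2}+\frac\gamma6\sum_z\av{(Y_zu)^2}\le N .
\end{equation}
By a cutoff in the energy, every smooth $\Psi$ with derivatives of polynomial growth satisfies
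\begin{equation}\label{weak}
\av{u\,(\lambda+A-\gamma S)\Psi}=\cN^{-1}\av{J\Psi}.
\end{equation}

\subsection*{Families of test functions}
An \emph{$r$-letter} is a centered smooth function of one stretch, with derivatives of polynomial growth. A \emph{$p$-letter} is a centered polynomial in one momentum. A \emph{monomial} is a product of letters evaluated at distinct variables. Monomials with different sets of variables are orthogonal under $\mu$.

A \emph{family} $(\Psi_x)$ is indexed by a subset of $\Z_N^n$, with $n$ fixed. Each $\Psi_x$ is a linear combination, with bounded coefficients, of boundedly many monomials of bounded length, whose letters belong to a fixed finite set. The family is \emph{regular} if each of these monomials has a letter near each of $x_1,\dots,x_n$. A regular family satisfies the Bessel inequality
\begin{equation}\label{bessel}
\sum_x\av{f\Psi_x}^2\le C\av{f^2},
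\end{equation}
by lemma \ref{lem:ens} of the appendix.

For a function $U$ on a subset of $\Z_N^n$, and for a family $\Psi$, we set
\[
\|U\|^2=\frac1N\sum_x|U(x)|^2,\qquad [\Psi]=\|\av{u\Psi_\cdot}\| .
\]
We write $\Psi\equiv\Psi'$ if $[\Psi-\Psi']\prec1$. Bounds on $[\,\cdot\,]$ survive any change of index of bounded multiplicity, and we use this without further mention.

\begin{lemma}\label{lem:basic}
Let $\Psi$ be regular, and let $z,z'$ be sites depending on $x$ and near each other. Then $A\Psi$ and $Y_z\Psi$ are regular, and
\[
[\Psi]\le C\lambda^{-1/2},\qquad [Y_z\Psi]\le C,\qquad [A\Psi]\le C .
\]
If $\Psi_x$ is odd under the exchange of $p_z$ and $p_{z'}$, then $[\Psi]\le C$.
\end{lemma}

\begin{proof}
Split a monomial into clusters separated by gaps larger than $4$. The derivations $A$ and $Y_z$ act on one cluster at a time. They turn it into a centered function of the variables within distance $2$ of it, and this proves regularity.

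The first bound follows from \eqref{bessel} and \eqref{energy}. For the second, write $\av{uY_z\Psi_x}=-\av{\Psi_xY_zu}$, apply \eqref{bessel} to the indices $x$ with a given $z$, and sum over $z$. Applying the second bound to $Y_z\Psi$ gives $[S\Psi]\le C$. The third bound then follows from \eqref{weak}, \eqref{bessel} and the estimate $\av{J^2}\le CN$ of lemma \ref{lem:ens}.

The field $Y_z$ rotates $(p_{z-1},p_z,p_{z+1})$ around $(1,1,1)$ with angular velocity $\sqrt3$, and each orbit is stable under permutations of these three momenta. By the Poincar\'e inequality on the circle, exchanging $p_z$ and $p_{z+1}$ changes $u$ by at most $C\av{(Y_zu)^2}^{1/2}$ in $L^2$. The exchange of $p_z$ and $p_{z'}$ is a product of boundedly many adjacent ones. If it transforms $u$ into $u'$, then $\av{u\Psi_x}=\frac12\av{(u-u')\Psi_x}$, and we conclude as for the second bound.
\end{proof}

The last statement allows us to permute nearby momenta in a regular family, at a bounded cost in $[\,\cdot\,]$.

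\subsection*{Restriction to diagonals}
For a translation invariant $U$ on $\Z_N^n$ let $\hat U(k)=N^{-1}\sum_xe^{-ik\cdot x}U(x)$. The wave numbers $k_i$ belong to $\frac{2\pi}N\Z\cap(-\pi,\pi]$, are added modulo $2\pi$, and have sum zero. We write $\int dk$ for $N^{1-n}\sum_k$, and $\int dq$ for $N^{-1}\sum_q$ in the case of one free wave number. Then $\|U\|^2=\int|\hat U|^2dk$. Set
\[
|k|_\lambda=\sqrt\lambda+\max_i|k_i|,\qquad \|U\|_s^2=\int|k|_\lambda^{2s}\,|\hat U|^2\,dk .
\]
Thus $\|U\|_1^2$ is comparable to $\lambda\|U\|^2+\sum_i\|\nabla_iU\|^2$.

A point $x$ is \emph{$\ell$-separated} if $|x_i-x_j|>\ell$ for all $i\neq j$. The \emph{thin set} of width $\ell$ consists of the points with $|x_i-x_j|\le\ell$ for at least two different pairs $\{i,j\}$. Widths are always bounded. We denote by $\chi_{ij}$ the indicator of $x_i=x_j$.

\begin{lemma}\label{lem:trace}
Let $U$, $E$, $G$ be translation invariant.

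(i) If $j\ne j'$ and $i,i'\notin\{j,j'\}$, the restriction of $U$ to $\{x_j=x_i+s,\ x_{j'}=x_{i'}+s'\}$ has squared norm $\prec\lambda\|U\|^2+\|\nabla_jU\|^2+\|\nabla_{j'}U\|^2$.

(ii) The restriction of $U$ to a thin set has norm $\prec\|U\|_1$. If $E$ is supported in a thin set, then $\|E\|_{-1}\prec\|E\|$.

(iii) We have $\|U|_{x_j=x_i}\|_{1/2}\le C\|U\|_1$. If $G$ is a function of $(x_l)_{l\ne j}$, then $\|\chi_{ij}G\|_{-1}\le C\|G\|_{-1/2}$.
\end{lemma}

\begin{proof}
The Fourier transform of the restriction in (i) is an integral of $\hat U$, times a phase, over $k_j$ and $k_{j'}$. Use the Cauchy-Schwarz inequality and $\iint(\lambda+q^2+q'^2)^{-1}dq\,dq'\le C\log(2/\lambda)$. A thin set is a bounded union of such sets, so (ii) follows from (i) and duality. For (iii) use in the same way $\int(|k|_\lambda^2+q^2)^{-1}dq\le C/|k|_\lambda$. Both bounds on the sums hold because $\sqrt\lambda\ge1/N$.
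\end{proof}

\section{A Boltzmann-Gibbs principle}\label{sec:bg}

In this section $Z=Z_x$ is the product of a fixed, arbitrary list of letters, placed at distinct variables with sites $x_i$. A letter is \emph{mobile} if moving it to a nearby unoccupied variable changes any such family by a family $\equiv0$. The $p$-letters are mobile by lemma \ref{lem:basic}. We first prove that $V'$ is mobile, and then reduce all letters to $V'$ and to $p$-letters.

To define correlation functions on the diagonals we use a \emph{relocation} $x\mapsto x^\circ$ of a set $I$ of indices. Take the $i\in I$ in increasing order, and move $x_i$ to the first site, at or to the right of it, at distance at least $3$ from the current positions of all the other points. This map commutes with translations and moves points by bounded distances. It moves a point only if it is near another one.

For a site $y$, choose two momenta $p_z,p_{z'}$ near $y$ which do not occur in $Z$, and put
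\[
\cD_yZ=V'(r_y)Z-\Theta\,\partial_{r_y}Z,\qquad\Theta=\tfrac12(p_z-p_{z'})^2 .
\]
This family, indexed by $(y,x)$, is regular. Indeed $\Theta-T$ is centered, and so is $V'\phi-T\phi'$ for every $\phi$. Changing $z,z'$ has a bounded cost.

\begin{lemma}\label{lem:tension}
We have $\cD_yZ\equiv\cD_{y-1}Z$. In particular the letter $V'$ is mobile.
\end{lemma}

\begin{proof}
Call $y$ \emph{free} if it is at distance at least $3$ from all the letters of $Z$. In this case $\cD_yZ-\cD_{y-1}Z=F_yZ$, and $AZ$ does not depend on $p_y$. For $0<\alpha\le1/2$ consider the statement
\[
(\mathrm P_\alpha)\qquad [F_yZ]\le C\lambda^{-\alpha}\ \text{ on the set where $y$ is free, for every list of letters.}
\]
Lemma \ref{lem:basic} gives $(\mathrm P_{1/2})$. Assume $(\mathrm P_\alpha)$ and put $\beta=\lambda^{-\alpha/2}$. We shall prove that $[\cD_yZ-\cD_{y-1}Z]\le C\beta$ without restriction on $y$. This contains $(\mathrm P_{\alpha/2})$, so the lemma follows by iteration.

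\emph{Step 1: $y$ is free and near a letter of $Z$.}
For any free site $y$, let $y^+$ be the next free site. It is near $y$, and
\[
(F_y-F_{y^+})Z=A\big((p_y-p_{y^+})Z\big)-(p_y-p_{y^+})AZ .
\]
The last term is odd under an exchange, so $[(F_y-F_{y^+})Z]\le C$. The free sites form a cycle of length at least $N/2$. On this cycle the function $f(y)=\av{uF_yZ}$ satisfies
\[
\max_yf(y)^2\le\frac2N\sum_yf(y)^2+2\Big(\sum_yf(y)^2\Big)^{1/2}\Big(\sum_y(f(y^+)-f(y))^2\Big)^{1/2}.
\]
Sum over $x$ and divide by $N$. The result is at most $C(N^{-1}\lambda^{-2\alpha}+\lambda^{-\alpha})\le C\beta^2$. Boundedly many $y$ are near a letter of $Z$, so $[F_yZ]\le C\beta$ on this set.

\emph{Step 2: $y$ is any site near a letter of $Z$.}
After permuting nearby momenta, we may assume that $p_y$ does not occur in $Z$, that $z=y$, and that $z'$ is free. Then $AZ$ is the sum of $p_y(\partial_{r_{y-1}}-\partial_{r_y})Z$ and of a function independent of $p_y,p_{z'}$. Since $p_y(p_y-p_{z'})=\Theta+\frac12(p_y^2-p_{z'}^2)$, we get
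\[
A\big((p_y-p_{z'})Z\big)=\cD_yZ-\cD_{y-1}Z-F_{z'}Z+\Psi,
\]
where $\Psi$ is odd under the exchange of $p_y$ and $p_{z'}$. It is regular because all the other terms are. Lemma \ref{lem:basic} and step 1 give $[\cD_yZ-\cD_{y-1}Z]\le C\beta$.

Summing over a bounded interval of sites $y$, we see that a letter $V'$ which is near another letter can be moved to a nearby unoccupied stretch at cost $C\beta$.

\emph{Step 3: $y$ is any free site.}
Write $y=x_1$, and call $\psi_2,\dots,\psi_n$ the letters of $Z$. Let $I'$ be the set of indices of the $p$-letters, and relocate $I=\{1\}\cup I'$. In this step $Z$ is evaluated at $x^\circ$, and $Z^j$ denotes $Z$ without its letter $\psi_j$. Define on $\Z_N^n$
\[
U=\av{u\,V'(r_{x_1^\circ})Z},\qquad U^j=\av{u\,p_{x_1^\circ}V'(r_{x_j^\circ})Z^j},\quad j\in I'.
\]
All functions are set to zero if two $r$-letters of $Z$ coincide, a condition which does not involve the indices in $I$.

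Decreasing $x_i$ by one, for $i\in I$, decreases $x_i^\circ$ by one, up to bounded moves of letters which have index in $I$ and are near another letter. These moves cost at most $C\beta$. Writing $O(\beta)$ for a function of norm at most $C\beta$, we have for $j\in I'$
\begin{gather*}
\nabla_1U=\av{uF_{x_1^\circ}Z}+O(\beta),\qquad \nabla_jU^j=\av{u\,p_{x_1^\circ}F_{x_j^\circ}Z^j}+O(\beta),\\
\nabla_jU=O(\beta),\qquad\nabla_1U^j=O(\beta).
\end{gather*}
The last two relations hold because the letter displaced is a $p$-letter. Now
\[
A(p_{x_1^\circ}Z)=F_{x_1^\circ}Z+\sum_{i\notin I}p_{x_1^\circ}(p_{x_i+1}-p_{x_i})\partial_{r_{x_i}}Z+\sum_{j\in I'}p_{x_1^\circ}F_{x_j^\circ}\psi_j'(p_{x_j^\circ})Z^j .
\]
The left side and the first sum are bounded in $[\,\cdot\,]$ by lemma \ref{lem:basic}. In the second sum, $\psi'_j-\mu(\psi_j')$ is a letter sitting next to $F_{x_j^\circ}$, so its contribution is $O(\beta)$ by step 2. Therefore
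\[
\nabla_1U=-\sum_{j\in I'}\mu(\psi_j')\,\nabla_jU^j+O(\beta).
\]
Take the scalar product with $\nabla_1U$. In Fourier variables one sees that
\[
|(\nabla_1U,\nabla_jU^j)|\le\|\nabla_jU\|\,\|\nabla_1U^j\|\le C\beta^2 .
\]
Hence $\|\nabla_1U\|\le C\beta$. Undoing the relocation costs $C\beta$, and the proof is complete.
\end{proof}

By a \emph{local function} we now mean a fixed linear combination of monomials.

\begin{prop}\label{prop:bg}
Let $f$ be a local function with $\tilde f(m)=O(|m|^3)$. Then $(\tau_yf)Z_x\equiv0$ on the set of $(y,x)$ where the two factors have no variable in common. In particular every letter is mobile.
\end{prop}

\begin{proof}
Call \emph{basic} the three mobile letters $V'(r)$, $p$ and $p^2-T$. Their Gibbs averages vanish at $m=0$. They form a system of local coordinates there, since tension, velocity and temperature do.

We first observe that a family of monomials with three basic letters near each other is $\equiv0$. To see this, treat their sites $y_1,y_2,y_3$ as independent indices and relocate them. The correlation $U$ of the monomial with $u$ satisfies $\lambda\|U\|^2+\sum_{l\le3}\|\nabla_{y_l}U\|^2\prec1$, by mobility. Lemma \ref{lem:trace}(i) gives the claim.

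Next, every $r$-letter can be written as $\psi=V'\phi-T\phi'$ (Stein's equation), where
\[
\phi(r)=\frac1T\,e^{V(r)/T}\int_r^\infty\psi\, e^{-V/T}=-\frac1T\,e^{V(r)/T}\int_{-\infty}^r\psi\, e^{-V/T}.
\]
By \eqref{V} and the equation, $\phi$ and its derivatives grow at most polynomially. Suppose $\psi$ sits at $r_s$, and let $Z'$ be the rest of the monomial. Apply lemma \ref{lem:tension} to $\phi(r_s)Z'$, between $s$ and a nearby site $s'$ with $r_{s'}$ unoccupied. This gives
\begin{equation}\label{rrule}
\psi(r_s)Z'\equiv\big\{V'(r_{s'})\phi(r_s)+(\Theta-T)\phi'(r_s)\big\}Z' .
\end{equation}

Likewise a $p$-letter is $\psi=p\phi-T\phi'$ with $\phi$ a polynomial. Move it to a site $s$ such that $p_{s\pm1}$ are unoccupied, and take $\Theta=\frac12(p_{s+1}-p_{s-1})^2$. Since
\[
\tfrac12Y_s\big((p_{s+1}-p_{s-1})\phi(p_s)\big)=\Theta\phi'(p_s)+\tfrac12(p_{s+1}+p_{s-1})\phi(p_s)-p_s\phi(p_s),
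\]
lemma \ref{lem:basic} gives
\begin{equation}\label{prule}
\psi(p_s)Z'\equiv\big\{\tfrac12(p_{s+1}+p_{s-1})\phi(p_s)+(\Theta-T)\phi'(p_s)\big\}Z' .
\end{equation}

In \eqref{rrule} and \eqref{prule} the bracket has the same Gibbs average as $\psi$ for every $m$, by integration by parts. Moreover $\Theta-T=\frac12(p_z^2-T)+\frac12(p_{z'}^2-T)-p_zp_{z'}$, so each monomial of the bracket contains a new basic letter.

Apply these rules to the non-basic letters of $f$ and to those created on the way. Discard a monomial as soon as its part coming from $f$ contains three basic letters. The process stops, because each application increases the number of basic letters. What remains of $f$ is a polynomial $\Pi$ of degree at most $2$ in the basic letters, with its factors at distinct variables near $y$. Its coefficients do not depend on $(y,x)$, and by mobility the placement of the factors does not matter.

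The discarded terms have Gibbs average $O(|m|^3)$. So $\Pi$, evaluated at the Gibbs averages of the basic letters, is $O(|m|^3)$. These averages are local coordinates, hence $\Pi=0$. The last assertion is the case $f=\psi-\tau_s\psi$.
\end{proof}

For $a\in\{+1,0,-1\}^n$ we define, relocating all the indices,
\[
U_a(x)=\Big\langle u\prod_{i=1}^n\xi^{a_i}_{x_i^\circ}\Big\rangle .
\]
Each mode is a sum of two letters. Lemma \ref{lem:basic} and mobility therefore give
\begin{equation}\label{H1}
\|U_a\|_1\prec1\qquad\text{for every }a .
\end{equation}

\begin{cor}\label{cor}
Let $f_1,\dots,f_n$ be centered local functions, and let $\Pi_i$ be the Taylor polynomial of degree $2$ of $\tilde f_i$ at $0$. Expand the formal product $\prod_i\Pi_i(m(x_i))$, and replace each term $m^{b_1}(y_1)\cdots m^{b_l}(y_l)$ by $U_b(y)$. If $\ell$ is large enough, then on the $\ell$-separated points the result differs from $\av{u\prod_i\tau_{x_i}f_i}$ by a function of norm $\prec1$.
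\end{cor}

\begin{proof}
Substitute in $\Pi_i$ the function $\xi^b_0$ for $m^b$ in the linear terms, and $\xi^b_0\xi^c_1$ for $m^bm^c$ in the quadratic ones. This gives a local function with Gibbs average $\Pi_i$. By proposition \ref{prop:bg} it may replace $f_i$, for one $i$ at a time. Then use mobility.
\end{proof}

\section{Correlation functions of the normal modes}\label{sec:hier}

Let $n\ge2$. The expansion \eqref{H} of the current of the $i$-th mode leads to the functions
\begin{gather*}
B_{a,i}(x)=\frac12\sum_{b,c}H^{a_i}_{bc}\,U_{(a_1,\dots,a_{i-1},b,c,a_{i+1},\dots,a_n)}(x_1,\dots,x_i,x_i,\dots,x_n),\\
\cJ_i=va_iU_a+B_{a,i}.
\end{gather*}
For $i<j$, let $a[ij;c]$ be obtained from $a$ by replacing $a_i$ with $c$ and deleting $a_j$. We view $U_{a[ij;c]}$ as a function of $(x_l)_{l\ne j}$.

Call a function $G$ \emph{mild} if $\|G\|_{1/2}\prec1$. By \eqref{H1} and lemma \ref{lem:trace}, the restriction of any $U_b$ to one or several diagonals is mild. In particular
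\begin{equation}\label{Bhalf}
\|B_{a,i}\|_{1/2}\prec1 .
\end{equation}
If $G$ is mild, then $\|\nabla_lG\|\prec1$ and, by lemma \ref{lem:trace}(iii),
\begin{equation}\label{mild}
\|\chi_{ij}\nabla_lG\|_{-1}\prec1 .
\end{equation}

\begin{prop}\label{prop:hier}
For every $a$ of length $n\ge2$,
\begin{equation}\label{hier}
\sum_i\nabla_i\cJ_i+\sum_{i<j}\chi_{ij}\sum_cH^c_{a_ia_j}\nabla_iU_{a[ij;c]}=-\sum_{i<j}s_{ij}\chi_{ij}+E_a+E'_a,
\end{equation}
where $\|E_a\|_{-1}\prec1$, $\|E_a'\|^2\le C/(N\cN^2)$, and the $s_{ij}$ are constants with $|s_{ij}|\le CN^{1-n/2}$. For $a=(+,+)$ we have $s_{12}=vT/\cN$.
\end{prop}

\begin{proof}
Write $E\simeq E'$ if $E-E'$ agrees, outside a thin set, with a function whose norm $\|\cdot\|_{-1}$ is $\prec1$. All the terms of \eqref{hier} other than $E_a$ have norm $\prec1$. By lemma \ref{lem:trace}(ii), it is enough to prove \eqref{hier} with $\simeq$ and without $E_a$.

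We shall use the following observation. If $G$ is a function of $(x_l)_{l\ne j}$ with $\|G\|\prec1$, and $s$ is bounded, then
\begin{equation}\label{collapse}
\mathbf 1_{\{x_j=x_i+s\}}\,G\simeq\chi_{ij}\,G .
\end{equation}
Indeed the difference is $\nabla_j$ of a function of norm $\prec1$.

Let $\pi^{ab}=\delta_{ab}+\sum_cC_{abc}\xi^c$. The function $\xi^a_0\xi^b_0-\pi^{ab}_0$ is orthogonal to the constants and to the modes, so its Gibbs average is $O(|m|^2)$. We apply \eqref{weak} to
\[
\Phi_x=\prod_i\xi^{a_i}_{x_i}-\sum_{i<j}\chi_{ij}\,\pi^{a_ia_j}_{x_i}\,\Xi_{ij},\qquad \Xi_{ij}=\prod_{l\ne i,j}\xi^{a_l}_{x_l}.
\]
Outside a thin set this family is regular. Since $|k|_\lambda\ge\sqrt\lambda$, lemma \ref{lem:basic} gives $\lambda\av{u\Phi}\simeq0$.

Let $\Phi^{(i)}$ be the same expression built on the indices other than $i$. If $X$ is a derivation with $X\xi^b_y=-\nabla g^b_y$, the Leibniz rule gives
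\begin{equation}\label{leibniz}
-X\Phi=\sum_i\nabla_i\big(g^{a_i}_{x_i}\Phi^{(i)}\big)-\sum_{i<j}\chi_{ij}\sum_cC_{a_ia_jc}\nabla_i\big(g^c_{x_i}\Xi_{ij}\big).
\end{equation}

\emph{The noise.}
For $X=Y_z$ we can take for $g^b_y$ a polynomial in $p_{z-1},p_z,p_{z+1}$ which vanishes unless $y\in\{z-1,z\}$. Fix $z$, and let $x$ be outside a thin set. Each monomial of $g^{a_i}_{x_i}\Phi^{(i)}$ has a letter near every $x_l$ which is not near $z$. So a given set of variables occurs for boundedly many $x$, and lemma \ref{lem:ens} applies. The same holds for $g^c_{x_i}\Xi_{ij}$ on separated points.

Insert \eqref{leibniz} in $\av{uS\Phi}=-\frac16\sum_z\av{Y_zu\,Y_z\Phi}$ and use \eqref{energy}. Outside a thin set we obtain a sum of terms $\nabla_iG$ and $\chi_{ij}\nabla_iG$ with $\|G\|\le C$. Hence $\av{uS\Phi}\simeq0$, and \eqref{weak} becomes
\begin{equation}\label{red}
\av{uA\Phi}\simeq\cN^{-1}\av{J\Phi}.
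\end{equation}

\emph{The source.}
Outside a thin set, the points $x_i$ form $n'$ clusters far enough apart that no term of $J$ meets two of them. Either $n'=n$, or $n'=n-1$ and one cluster is a pair $\{i,j\}$. Then $\Phi_x$ is a product of one centered factor per cluster.

By lemma \ref{lem:ens}, a monomial with $l$ letters has expectation $O(N^{-l/2})$. The terms of $J$ are monomials with two letters. Those which meet no cluster contribute $N\cdot O(N^{-(n'+2)/2})$ in total. Each of the boundedly many others contributes $O(N^{-n'/2})$, apart from the $\mu$-mean of its product with the factor that it meets. This mean vanishes unless the cluster is the pair.

There are $O(N^{n'})$ points $x$ with $n'$ clusters, so the terms $O(N^{-n'/2})$ have squared norm $O(1/N)$. Multiplied by $-\cN^{-1}$, they define $E'_a$. On separated points $\av{\Xi_{ij}}$ is a constant, of size $O(N^{1-n/2})$. By \eqref{collapse},
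\[
\cN^{-1}\av{J\Phi}\simeq\sum_{i<j}s_{ij}\chi_{ij}-E'_a,\qquad s_{ij}=\cN^{-1}\av{\Xi_{ij}}\sum_s\mu\big(J\xi^{a_i}_0\xi^{a_j}_s\big).
\]
Since $\sum_s\mu(Jp_0\rho_s)=-T^2$, we find $s_{12}=vT/\cN$ for $a=(+,+)$.

\emph{The Hamiltonian part.}
Take $X=A$ in \eqref{leibniz}, and put $W_i=\av{u\,w^{a_i}_{x_i}\Phi^{(i)}}$. By corollary \ref{cor}, $\av{u\,w^c_{x_i}\Xi_{ij}}$ is, on separated points, the sum of $vc\,U_{a[ij;c]}$ and of a mild function. By the same corollary, there is $\ell\ge1$ such that $W_i-\cJ_i$ has norm $\prec1$ on the $\ell$-separated points. Let $P_i$ be the restriction of $W_i-\cJ_i$ to the other points, and let $E=\sum_l\nabla_lP_l$. Using \eqref{mild} we obtain
\begin{equation}\label{Apart}
-\av{uA\Phi}\simeq\sum_i\nabla_i\cJ_i+E-\sum_{i<j}\chi_{ij}\sum_cvc\,C_{a_ia_jc}\nabla_iU_{a[ij;c]} .
\end{equation}
Outside a thin set the left side has bounded norm, by lemma \ref{lem:basic}. The two sums, and the terms neglected in \eqref{Apart}, have norm $\prec1$ there. Consequently $E$ also has norm $\prec1$ outside a thin set.

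The function $E$ vanishes unless $x_j=x_i+s$ for some $i<j$ and some $|s|\le\ell+1$. By \eqref{collapse}, we may sum it over $s$ and put the result on the diagonal. When $(x_l)_{l\neq j}$ is sufficiently separated, the term $\nabla_jP_j$ telescopes in this sum. Therefore
\[
E\simeq\sum_{i<j}\chi_{ij}\sum_{l\ne j}\nabla_l\bar P_l^{ij},\qquad \bar P^{ij}_l=\sum_{|s|\le\ell}(W_l-\cJ_l)\big|_{x_j=x_i+s}.
\]
We examine the terms of $\bar P^{ij}_l$ on sufficiently separated points. By \eqref{mild}, mild functions can be dropped.
\begin{itemize}
\item The restriction of $\cJ_l$ to $x_j=x_i$ is mild. Since $\|\nabla_j\cJ_l\|\prec1$, so is its restriction to $x_j=x_i+s$.
\item For $l\ne i,j$, the factor of $W_l$ located near $x_i$ is a translate of $\xi^{a_i}_0\xi^{a_j}_s-\delta_{s0}\pi_0^{a_ia_j}$, whose Gibbs average is $O(|m|^2)$. All the terms given by corollary \ref{cor} have the argument $x_i$ repeated, and they are mild.
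\item For $l=i$ this factor, summed over $s$, is a translate of $f=w^{a_i}_0\sum_{|s|\le\ell}\xi^{a_j}_s$, and
\[
\tilde f(m)=\mu(f)+\sum_cK_{a_ia_jc}\,m^c+O(|m|^2).
\]
The constant gives a function independent of $x_i$, which $\nabla_i$ annihilates. By corollary \ref{cor}, the rest gives $\sum_cK_{a_ia_jc}U_{a[ij;c]}$ plus a mild function.
\end{itemize}
We conclude that $E\simeq\sum_{i<j}\chi_{ij}\sum_cK_{a_ia_jc}\nabla_iU_{a[ij;c]}$. Substitute this in \eqref{Apart}, and use \eqref{sym} and \eqref{red}.
\end{proof}

We now write \eqref{hier} in Fourier variables. Let $k[ij]$ be obtained from $k$ by replacing $k_i$ with $k_i+k_j$ and deleting $k_j$. Define the frequency and the contraction terms
\[
\Omega_a(k)=v\sum_ia_ik_i,\qquad \cC_{ij}(k)=(k_i+k_j)\sum_cH^c_{a_ia_j}\hat U_{a[ij;c]}(k[ij]).
\]
The symbol of $\nabla$ is $iq+O(q^2)$. By \eqref{H1} and \eqref{Bhalf}, the terms $O(q^2)$ can be absorbed in $E_a$. We obtain
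\begin{equation}\label{four}
\Omega_a\hat U_a+\sum_ik_i\hat B_{a,i}+\sum_{i<j}\cC_{ij}=\cS_a+|k|_\lambda\cR_a+\cR'_a,
\end{equation}
where
\begin{equation}\label{rest}
\int|\cR_a|^2\prec1,\qquad\int|\cR'_a|^2\le\frac C{N\cN^2},\qquad |\cS_a|^2\le CN^{n-2}\sum_{i<j}\mathbf 1_{\{k_l=0\ \forall l\ne i,j\}} .
\end{equation}
For $a=(+,+)$ we have $|\cS_a|=vT/\cN$.

\section{Even potentials: damping of the modes}\label{sec:even}

In this section $V$ is even. By \eqref{H} and \eqref{parity}, only two couplings appear in \eqref{four}. A heat mode is coupled to two sound modes of equal sign, and a sound mode is coupled to a pair formed by a sound mode and a heat mode. Set
\[
h_a(k)=\max_{i:\,a_i=0}|k_i|,\qquad \cM_a=\int\big(|\Omega_a|+h_a^{3/2}\big)|\hat U_a|^2\,dk,\qquad\Lambda=1+\frac1{\lambda N},
\]
with $h_a=0$ if $a$ contains no heat mode.

\begin{prop}\label{prop:even}
For every $a$ we have $\cM_a\prec\Lambda$. If $a_i\neq0$, then $\|B_{a,i}\|^2\prec\Lambda$.
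\end{prop}

By \eqref{H1} we have $\cM_a\prec\lambda^{-1}$. The proposition thus follows by applying the next lemma successively with $M=\Lambda\lambda^{-(7/8)^l}$, $l=0,1,2,\dots$

\begin{lemma}\label{lem:iter}
Let $M=M(\lambda,N)\ge\Lambda$, and assume that $\cM_a\prec M$ for every $a$. Then $\cM_a\prec M^{7/8}$ for every $a$, and
\begin{equation}\label{Bsound}
\|B_{a,i}\|^2\prec M\qquad\text{if }a_i\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the quadratic terms.}
Let $a_i\ne0$. Then $\hat B_{a,i}(k)$ is a combination of integrals $\int\hat U_{a'}\,dq$, in which the $i$-th mode is replaced by a sound mode of wave number $q$ and a heat mode of wave number $k_i-q$. The frequency $\Omega_{a'}$ is affine in $q$ with slope $\pm v$. Hence
\[
\int\frac{dq}{|\Omega_{a'}|+\lambda+N^{-1}}\le C\log\frac2\lambda .
\]
Since $(\lambda+N^{-1})\|U_{a'}\|^2\prec\Lambda$, the Cauchy-Schwarz inequality gives \eqref{Bsound}.

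Let $a_i=0$. Now the two new modes are sound modes of equal sign. Suppose that $|k|_\lambda\le1/2$ and $|\Omega_a|\le v|k_i|/2$. For $|q|\le1$ we have $\Omega_{a'}=\Omega_a\pm vk_i$, so that $|\Omega_{a'}|\ge v|k_i|/2$. Thus $|k_i|+q^2\le C(|\Omega_{a'}|+q^2)$ for all $q$. For $k_i\neq0$ we have $\int(|k_i|+q^2)^{-1}dq\le C|k_i|^{-1/2}$, and we obtain
\begin{equation}\label{Bheat}
\int_{|k|_\lambda\le1/2,\ |\Omega_a|\le v|k_i|/2}|k_i|^{1/2}\,|\hat B_{a,i}|^2\,dk\prec M .
\end{equation}

\emph{Step 2: dyadic decomposition.}
Divide the wave numbers into $O(\log^3(2/\lambda))$ cells
\[
\Sigma=\big\{K\le|k|_\lambda<2K,\quad \eta\le|\Omega_a|+\lambda<2\eta,\quad\zeta\le h_a+\lambda<2\zeta\big\}.
\]
Fix a nonempty cell and put $X=\int_\Sigma|\hat U_a|^2$. By \eqref{H1},
\begin{equation}\label{KX}
K^2X\prec1 .
\end{equation}
We shall prove, uniformly in the cell, that
\begin{align}
\zeta^{3/2}X&\prec M^{3/4}\qquad\text{if }\eta\le2v\zeta,\label{claim1}\\
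\eta X&\prec M^{7/8}.\label{claim2}
\end{align}
These bounds imply the lemma, because $\zeta^{3/2}\le C\eta$ when $\eta>2v\zeta$.

To estimate $\cC_{ij}$ on a set, we integrate first over the \emph{fibre} where $k[ij]$ is fixed. The fibre is parametrized by $k_i$, or by $k_j$. An interval of length $s$ in it has measure at most $s+N^{-1}$.

\emph{Step 3: proof of \eqref{claim1}.}
Put $Q=\zeta^{1/2}M^{-1/4}$. If $K^2\ge\zeta^{3/2}$ or $K\ge Q/100$, the claim follows from \eqref{KX}. We assume that neither holds. Then $\zeta<2K<Q/50\le\zeta^{1/2}/50$. It follows that $Q<1/50$ and $\lambda<4K^2<\zeta/2$. In particular $\zeta/2\le h_a<2\zeta$ on $\Sigma$, and $\zeta\ge1/N$.

It is enough to treat the part $\Sigma_i$ of $\Sigma$ where $h_a=|k_i|$, for a given $i$ with $a_i=0$. Let $a'$ be obtained by replacing $a_i$ with $(+,+)$. We use equation \eqref{four} for $a'$ on the set
\[
\Sigma'=\big\{(k_1,\dots,k_{i-1},q,k_i-q,k_{i+1},\dots,k_n):\ k\in\Sigma_i,\ Q\le q\le2Q\big\}.
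\]
On this set $|\cdot|_\lambda$ is of order $Q$. The range of $q$ has measure of order $Q$, since $Q\ge50/N$. The contraction of the two new modes equals $k_iH^0_{++}\hat U_a(k)$. Its squared norm on $\Sigma'$ is at least a constant times $Q\zeta^2\int_{\Sigma_i}|\hat U_a|^2$. We bound the squared norms on $\Sigma'$ of all the other terms of the equation.
\begin{itemize}
\item The source vanishes, because the two new wave numbers and their sum are nonzero.
\item We have $|\Omega_{a'}|=|\Omega_a+vk_i|\le C\zeta$. By \eqref{H1}, the frequency term gives $\prec\zeta^2/Q^2$.
\item The quadratic terms of the sound modes and the two remainders give $\prec Q^2M$. Here we use \eqref{Bsound}, \eqref{rest} and $N^{-1}\le\lambda M$.
\item The heat modes have wave number at most $2\zeta$. By \eqref{Bhalf}, their quadratic terms give $\prec\zeta^2/Q$.
\item In a contraction of two old modes the fibre has measure $O(K)$, the prefactor is $O(K)$, and the argument of $\hat U$ still contains $q$. By \eqref{H1} we get $\prec K^3/Q^2\le\zeta^2/Q^2$.
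\item In a contraction of a new mode with an old one, the other new wave number is constant on the fibre. The sum of the two new wave numbers is at most $2\zeta$ in absolute value, so the fibre has measure $O(\zeta)$. By \eqref{H1} we get $\prec\zeta$.
\end{itemize}
With our choice of $Q$, all these bounds are at most $\zeta M^{1/2}$. Thus $Q\zeta^2X\prec\zeta M^{1/2}$, which is \eqref{claim1}.

\emph{Step 4: proof of \eqref{claim2}.}
By \eqref{KX} we may assume $K\le1/4$ and $\eta>8K^2$. Then $|\Omega_a|\ge\eta/2$ on $\Sigma$. Since $\Omega_a$ is a multiple of $2\pi v/N$, we also have $N^{-1}\le C\eta$. We use equation \eqref{four} for $a$ on $\Sigma$. The frequency term has squared norm at least $\eta^2X/4$. The squared norms of the other terms are bounded as follows.
\begin{itemize}
\item On the support of the $(i,j)$ term of the source, $\Omega_a=v(a_i-a_j)k_i\neq0$. So $|k_i|\le C\eta$ there, and \eqref{rest} gives $C\eta$.
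\item The quadratic terms of the sound modes and the remainders give $\prec K^2M$.
\item Let $a_i=0$. Where $v|k_i|<2|\Omega_a|$ we have $k_i^2\le C\eta|k|_\lambda$, and by \eqref{Bhalf} the term $k_i\hat B_{a,i}$ gives $\prec\eta$. The rest of $\Sigma$ is empty unless $\eta\le2v\zeta$, and by \eqref{Bheat} it gives $\prec\zeta^{3/2}M$.
\item In a contraction of a sound mode with a heat mode, $\Omega_a$ has slope $\pm v$ along the fibre. The fibre therefore has measure $O(\eta)$, and \eqref{H1} gives $\prec\eta$.
\item Two sound modes of equal sign contract into a heat mode of wave number $k_*=k_i+k_j$. Let $a''=a[ij;0]$, so that $\Omega_{a''}=\Omega_a\mp vk_*$. If $v|k_*|\le4\eta$, then $k_*^2\le C\eta^{1/2}h_{a''}^{3/2}$. Otherwise $|\Omega_{a''}|\ge v|k_*|/2$, and $k_*^2\le CK|\Omega_{a''}|$. The fibre has measure $O(K)$ and $K\le\eta^{1/2}$, so we get at most $CK\eta^{1/2}\cM_{a''}\prec K\eta^{1/2}M$.
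\end{itemize}
Dividing by $\eta$, we arrive at
\begin{equation}\label{etaX}
\eta X\prec1+\frac{MK}{\eta^{1/2}}+\frac{M\zeta^{3/2}}\eta\,\mathbf 1_{\{\eta\le2v\zeta\}} .
\end{equation}
If $\eta\le K^2M^{2/3}$, then \eqref{claim2} follows from \eqref{KX}. If $\eta\le2v\zeta$ and $\eta\le\zeta^{3/2}M^{1/8}$, it follows from \eqref{claim1}. In the remaining cases the right side of \eqref{etaX} is at most $1+M^{2/3}+M^{7/8}$.
\end{proof}

\section{Bounds on the thermal conductivity}\label{sec:end}

\subsection*{Upper bound on the Laplace transform}
This is the bound of \cite{bbo}, and we check that it holds in the present setting. Let $U(x,y)=\av{u\,V'(r_x)p_y}$. By lemma \ref{lem:basic} and translation invariance, $\|U\|_1\le C$. Hence $\max|U|\le\int|\hat U|\le C\lambda^{-1/4}$. On the other hand
\[
\frac{\hat\kappa_N(\lambda)}{\sqrt{1+\hat\kappa_N(\lambda)}}=\frac{\av{uJ}}N=-\frac12\big(U(0,0)+U(0,1)\big).
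\]
Therefore
\begin{equation}\label{upper}
\hat\kappa_N(\lambda)\le C\lambda^{-1/2}.
\end{equation}

\subsection*{Lower bound on the Laplace transform}
Take $a=(+,+)$. For any $V$, \eqref{Bhalf} gives $\|B_{a,i}\|^2\prec\theta$ with $\theta=\lambda^{-1/2}$. For even $V$, proposition \ref{prop:even} allows us to take $\theta=\Lambda$.

Consider \eqref{four} at $k=(q,-q)$, for $|q|\le q_0=\sqrt{\lambda/\theta}$. The frequency term and the contraction both vanish. This set of $q$ has measure at least $q_0/2\pi$, and $|k|_\lambda\le2\sqrt\lambda$ on it. Integrating the square of the equation, we get for every $\eps>0$
\[
\frac{v^2T^2q_0}{2\pi\cN^2}\le C_\eps\lambda^{-\eps}\big(q_0^2\theta+\lambda\big)+\frac C{N\cN^2}.
\]
For both values of $\theta$, the condition $\lambda\ge N^{-5/4}$ implies $Nq_0\ge N^{1/16}/2$. So for large $N$ the last term is absorbed by the left side, and $q_0/\lambda\prec\cN^2$. In other words,
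\begin{equation}\label{lower}
\begin{aligned}
\lambda^{-1/4}&\prec1+\hat\kappa_N(\lambda)&&\text{for any }V,\\
(\lambda+N^{-1})^{-1/2}&\prec1+\hat\kappa_N(\lambda)&&\text{for even }V .
\end{aligned}
\end{equation}

\begin{proof}[Proof of theorems \ref{th:even} and \ref{th:gen}]
The bound on $\hat\kappa_N(1/t)$ in theorem \ref{th:gen} is the first line of \eqref{lower}. By Bochner's theorem, $N^{-1}\E[J(t)J(0)]$ is the Fourier transform of a positive measure $\nu$, and
\[
\hat\kappa_N(\lambda)=\int\frac{\lambda}{\lambda^2+\omega^2}\,\nu(d\omega),\qquad 2T^2\kappa_N(t)=\int\frac{4\sin^2(\omega t/2)}{t\omega^2}\,\nu(d\omega).
\]
The second kernel is at most $5t/(1+t^2\omega^2)$. Hence $2T^2\kappa_N(t)\le5\hat\kappa_N(1/t)$, and \eqref{upper} gives the upper bounds.

The same kernel is at least $t/2$ for $|\omega|\le1/t$. Splitting the first integral at $|\omega|=1/t$, we obtain
\begin{equation}\label{taub}
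\hat\kappa_N(\lambda)\le\frac{4T^2}{\lambda t}\,\kappa_N(t)+2\lambda t\,\hat\kappa_N(1/t)\le\frac{4T^2}{\lambda t}\,\kappa_N(t)+C\lambda t^{3/2}.
\end{equation}
Fix $0<\delta<1/20$ and let $t\le bN$ be large. Both choices of $\lambda$ below then satisfy $\lambda\ge N^{-5/4}$.

For even $V$ take $\lambda=t^{-1-\delta}$. Since $\lambda+N^{-1}\le(1+b)/t$, \eqref{lower} gives $\hat\kappa_N(\lambda)\ge t^{1/2-\delta/2}$. The last term of \eqref{taub} is $Ct^{1/2-\delta}$. Thus $\kappa_N(t)\ge t^{1/2-2\delta}$.

For general $V$ take $\lambda=t^{-6/5-\delta}$. Then \eqref{lower} gives $\hat\kappa_N(\lambda)\ge t^{3/10}$, while the last term of \eqref{taub} is $Ct^{3/10-\delta}$. Thus $\kappa_N(t)\ge t^{1/10-2\delta}$.

Since $\delta$ is arbitrarily small, both theorems follow.
\end{proof}

\section{Appendix: Comparison of the ensembles}

We use the local limit theorem for densities \cite[Theorem 19.1]{br}. It concerns i.i.d.\ random vectors in $\R^d$ with finite nondegenerate covariance, such that some partial sum has a bounded density. The densities of the normalized sums then converge uniformly to the Gaussian density.

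The theorem applies to $r_x$, with $d=1$. It also applies to $(r_x,p_x,e_x)$, with $d=3$. Indeed, for three sites $(\sum p_x,\sum p_x^2)$ has a bounded density and is independent of the stretches, and $\sum r_x$ has a bounded density.

Let $f_l$ be the density of the sum of $l$ centered copies of the conditioned quantities. Under $\av\cdot$, the marginal on $l\le N/2$ sites has density $f_{N-l}(-s)/f_N(0)$ with respect to $\mu$, where $s$ is the centered sum over these sites. By the theorem this ratio is bounded for large $N$. So in each of the three ensembles
\begin{equation}\label{half}
\av{G^2}\le C\mu(G^2)\qquad\text{if $G$ depends on at most $N/2$ sites.}
\end{equation}

\begin{lemma}\label{lem:ens}
Let $(\Psi_x)$ be a family such that each set of variables is that of a monomial of $\Psi_x$ for boundedly many $x$ only. Then \eqref{bessel} holds. In particular it holds for regular families. Moreover $\av{J^2}\le CN$, and a monomial $Z$ with $l$ letters satisfies $|\av Z|\le CN^{-l/2}$.
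\end{lemma}

\begin{proof}
By duality, \eqref{bessel} is equivalent to $\av{(\sum_xc_x\Psi_x)^2}\le C\sum_xc_x^2$. We may assume that each $\Psi_x$ is a single monomial, of length at most $l$. Under $\mu$ the inequality follows from orthogonality.

Divide $\Z_N$ into $4l$ arcs of nearly equal length, and group the monomials according to the set of arcs that they meet. The number of groups is bounded, and each group depends on at most $N/2$ sites. Applying \eqref{half} to each group proves the inequality under $\av\cdot$.

The bound on $\av{J^2}$ is a special case. Finally, by invariance under permutations, $\av{Z}$ does not depend on the sites of the letters of $Z$. There are at least $N^l/2$ choices of these sites when $N$ is large, and \eqref{bessel} with $f=1$ gives the last assertion.
\end{proof}

\end{document}
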